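\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,parskip,enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathbf m}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\title{Exact factorizations of regular hypergraphs\\perturbed by random perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Fix $s\ge3$ and let $H$ be any $D$-regular $s$-uniform hypergraph on $n$ vertices, where $s\mid n$. After adding $C_s(\chi'(H)-D)+o(D)$ independent uniform perfect matchings to $H$, w.h.p.\ the edges can be partitioned exactly into perfect matchings. At least $\chi'(H)-D$ matchings are needed. In particular, $o(D)$ suffice when the codegrees are $o(D)$, so a vanishing proportion of random edges makes the Pippenger--Spencer theorem exact. No density or expansion is assumed, and $D$ may be a constant. The main tool is a contiguity theorem which allows a random regular hypergraph to be split according to locally dependent random degree sequences. Its proof uses the permanent inequality of Bristiel and Caputo and small-subgraph conditioning.
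\end{abstract}

\section{Introduction}
A \emph{factorization} of a hypergraph is a partition of its edges into perfect matchings. Frieze and P\'erez-Gim\'enez \cite{FP} showed that random regular hypergraphs of large enough constant degree have one. For general sparse regular hypergraphs one can only hope for approximate results, such as the theorem of Pippenger and Spencer \cite{PS}. Here we show that a small random perturbation always closes the gap between approximate and exact.

Throughout, $s\ge3$ is fixed and $n\to\infty$ with $s\mid n$. Hypergraphs are $s$-uniform with vertex set $[n]$, repeated edges are allowed, and $+$ denotes multiset union. The chromatic index $\chi'(H)$ is the least number of matchings that partition $H$. We write $U_{n,r,s}$ for the union of $r$ independent uniform perfect matchings and $H_{n,r,s}$ for the uniform simple $r$-regular hypergraph.

\begin{theorem}\label{thm:main}
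There is a constant $C=C(s)$, and for each $\eps>0$ a constant $r_0=r_0(s,\eps)$, such that the following holds. Let $H$ be any $D$-regular hypergraph, where $D=D(n)$ is arbitrary. If
\begin{equation}\label{eq:condition}
 r\ge C(\chi'(H)-D)+\eps D+r_0,
\end{equation}
then w.h.p.\ $H+U_{n,r,s}$ has a factorization.
\end{theorem}

A factorization of $H+U_{n,r,s}$ partitions $H$ into $D+r$ matchings, so $r\ge\chi'(H)-D$ is necessary. Thus \eqref{eq:condition} is best possible for every $H$, up to the constant $C$ and an additive $o(D)$. In particular, when $D\to\infty$, some $r=o(D)$ suffices if and only if $\chi'(H)=(1+o(1))D$.

The Pippenger--Spencer theorem says that for every $\eps>0$ there is $\delta>0$ such that $\chi'(H)\le(1+\eps)D$ whenever $H$ is $D$-regular and every pair of vertices lies in at most $\delta D$ edges. This hypothesis forces $D\ge1/\delta$ when $H$ is nonempty, so we obtain an exact form of that theorem.

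\begin{corollary}\label{cor:PS}
For every $\eps>0$ there is $\delta>0$ such that if $H$ is $D$-regular with all codegrees at most $\delta D$, and $r\ge\eps D$, then w.h.p.\ $H+U_{n,r,s}$ has a factorization.
\end{corollary}

Here $H$ itself need not have a single perfect matching. For example, its components could be Steiner systems whose orders are not divisible by $s$. On the way to Theorem \ref{thm:main} we prove that random perfect matchings absorb any regular hypergraph at linear cost.

\begin{theorem}\label{thm:absorb}
There is $C_0=C_0(s)$ such that if $H$ is $D$-regular and $r\ge C_0D$, then w.h.p.\ $H+U_{n,r,s}$ has a factorization.
\end{theorem}

Our starting point is the following result.

\begin{theorem}[\cite{FP}]\label{thm:FP}
If $r$ is fixed and $\log(r!)>\frac{r(s-1)}s\log r$, in particular if $r\ge e^s$, then $U_{n,r,s}$ and $H_{n,r,s}$ are mutually contiguous.
\end{theorem}

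So for fixed $r\ge e^s$ our results also hold with $H_{n,r,s}$ as the perturbation. For example, let $D$ be a constant, large in terms of $s$ and $\eps$, and let $H$ be \emph{any} linear $D$-regular hypergraph. Then almost all simple $\lceil(1+\eps)D\rceil$-regular hypergraphs containing $H$ have a factorization.

Single perfect matchings in $H_{n,r,s}$ go back to Cooper, Frieze, Molloy and Reed \cite{CFMR}. Apart from \cite{FP}, the closest exact decomposition theorems need degrees that are at least linear in $n$. Baranyai \cite{Ba} factorized complete hypergraphs, and Cheng, Glock and Lane \cite{CGL} regular Dirac hypergraphs. Hou and Zhang \cite{HZ} gave a criterion for hypergraphs of degree $\Omega(n)$ with many switches of bounded size, which covers random Steiner triple systems. Chatterjee, Ferber, Sales and Shurman \cite{CFSS} found the chromatic index of fairly dense random 3-graphs, repeatedly covering a remainder with fresh random edges. In our setting the whole hypergraph may have almost no short cycles, and then absorbers of bounded size are not available.

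Random perturbation was introduced by Bohman, Frieze and Martin \cite{BFM}. Krivelevich, Kwan and Sudakov \cite{KKS} found perfect matchings in perturbed dense hypergraphs. Espuny D\'iaz and Gir\~ao \cite{EG} and Dragani\'c and Keevash \cite{DK} studied Hamiltonicity of graphs perturbed by a random regular graph.

The idea of the proof is as follows. We colour some edges of $H$ at random. Each vertex then demands the colours that it is missing, and we ask the random matchings to meet all these demands at once. A fixed list of demands will typically not be met. Theorem \ref{thm:contig} shows that some outcome of the random colouring will, provided that the demands are locally dependent and have \emph{exactly} the same mean at every vertex. We prove this in Sections \ref{sec:demand}--\ref{sec:ssc}. The plan of that proof, and the idea of using the inequality of Bristiel and Caputo \cite{BC}, come from \cite{FP}; small-subgraph conditioning is due to Robinson and Wormald \cite{RW} and Janson \cite{Ja}. Sections \ref{sec:absorb} and \ref{sec:main} construct suitable random colourings.

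All our w.h.p.\ statements hold along every sequence of admissible inputs. Their error probabilities are therefore uniform in the input.

\paragraph{Use of AI} This paper, including its proofs, was produced by an AI system (Claude).

\section{Demands and the change of measure}\label{sec:demand}
Let $\Sigma=\{0,1,\ldots,k\}$, $k\ge1$, be a set of colours. A \emph{$(K,\Delta)$-demand of degree $r$} is a random array $\mm=(m_v(c))_{v\in[n],c\in\Sigma}$ of nonnegative integers with the following properties.
\begin{enumerate}[(D1)]
\item Always $\sum_cm_v(c)=r$ and $m_v(0)\ge1$ for each $v$, and $s\mid\sum_vm_v(c)$ for each $c$.
\item The mean $p_c=\E m_v(c)$ is positive and does not depend on $v$, and always $m_v(c)\le Kp_c$.
\item For all real $\theta_v(c)$,
\[
 \E\exp\Big\{\sum_{v,c}\theta_v(c)(m_v(c)-p_c)\Big\}\le\exp\Big\{K\sum_{v,c}p_c\theta_v(c)^2\Big\}.
\]
\item There is a \emph{dependency graph} on $[n]$ of maximum degree at most $\Delta$: the vectors $m_v$ on two disjoint sets with no edge between them are independent.
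\end{enumerate}
Note that (D2) gives $p_c\ge1/K$, $|\Sigma|\le Kr$ and $\Pp(m_v(c)\ge1)\ge1/K$.

Place $r$ points at each vertex, $N=rn$ in all. A \emph{configuration} is a partition of the points into $s$-sets, called hyperedges, and $P_n$ is the uniform law on configurations. Given a demand, we define a second law $Q_n$. Sample $\mm$. Independently at each vertex $v$, colour the points uniformly subject to colour $c$ being used $m_v(c)$ times, and let $\ell_x$ be the colour of point $x$. Then partition each colour class uniformly into hyperedges. Let $H(\mm)$ be the projection of this configuration to $[n]$.

\begin{theorem}\label{thm:contig}
For every $K\ge1$ there is $r_1=r_1(s,K)$ such that the following holds for all fixed $r\ge r_1$ and $\Delta$. If $\mm$ is a $(K,\Delta)$-demand of degree $r$, then $H(\mm)$, conditioned on being simple, is mutually contiguous to $H_{n,r,s}$ and to $U_{n,r,s}$.
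\end{theorem}

It is important that $r_1$ does not depend on $\Delta$. The case $m_v(c)\equiv1$ is Theorem \ref{thm:FP} for large $r$. Until the end of Section \ref{sec:ssc}, $r$ is large in terms of $s$ and $K$, and implicit constants may depend on $s,K,r,\Delta$.

Put $\pi_c=p_c/r$, so that each $\ell_x$ has law $\pi$. Let
\[
 N_c=\sum_vm_v(c),\qquad a_v(c)=\frac{m_v(c)-p_c}{\sqrt{p_c}}.
\]
By (D3), the covariance matrix of the whole array $(a_v(c))$ has operator norm at most $2K$. Call $\mm$ \emph{good} if
\[
 N_c\ge np_c/2\ \text{ for all }c,\qquad \Big\|\frac1n\sum_va_va_v^\T\Big\|\le3K.
\]
By (D4) and Chebyshev's inequality, $\mm$ is good w.h.p.

Let $T_s(j)$ be the number of partitions of a $j$-set into $s$-sets, so $T_s(j)=0$ if $s\nmid j$. Write $F\sim\ell$ if every hyperedge of $F$ is monochromatic under $\ell$, and define
\[
 Z(F)=\E_{\mm,\ell}\left[\one_{\{\mm\text{ good}\}}\one_{\{F\sim\ell\}}\frac{T_s(N)}{\prod_cT_s(N_c)}\right].
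\]
Without the first indicator this would be $Q_n(F)/P_n(F)$. Hence, uniformly over events $\mathcal A$,
\begin{equation}\label{eq:change}
 Q_n(\mathcal A)=\E_{P_n}[Z\one_{\mathcal A}]+o(1).
\end{equation}

Choose $\phi:\Sigma\to\R^k$ whose coordinates form an orthonormal basis of the mean zero functions in $L^2(\pi)$. Then $\phi$ is bounded and
\begin{equation}\label{eq:phi}
 \one_{\{c=c'\}}/\pi_c=1+\langle\phi(c),\phi(c')\rangle.
\end{equation}
For distinct points $x,y$ put $\Gamma_{xy}=\E[\phi(\ell_x)\phi(\ell_y)^\T]$, and let
\[
 \cC_n=\frac1N\sum_{x\ne y}\Gamma_{xy}\otimes\Gamma_{xy}.
\]
Call distinct points \emph{near} if their vertices are equal or adjacent in the dependency graph. Only near pairs contribute to the sum, so $\cC_n$ is a bounded symmetric matrix. Contiguity can be checked along subsequences. We may therefore assume that $k$ is constant, that $\pi$ and $\phi$ converge, and that $\cC_n\to\cC$.

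\section{The second moment}
We use the following inequality of Bristiel and Caputo \cite{BC}, which is the dual form of their entropy inequality. If $\kappa=\log(r!)/(r\log r)$, then the permanent of a nonnegative $r\times r$ matrix is at most the product of the $\ell_{1/\kappa}$ norms of its rows. Since $r^{r\kappa}=r!$, this says that for $f_{ij}\ge0$,
\begin{equation}\label{eq:BC}
 \frac1{r!}\sum_{\sigma\in S_r}\prod_{i=1}^rf_{i\sigma(i)}^\kappa\le\prod_{i=1}^r\Big(\frac1r\sum_{j=1}^rf_{ij}\Big)^\kappa.
\end{equation}
Note that $\kappa\to1$ as $r\to\infty$.

\begin{lemma}\label{lem:second}
We have $\E_{P_n}Z^2\to e^S$, where
\[
 S=\sum_{j\ge1}\frac{(s-1)^j}{2j}\tr\cC^j
\]
is a convergent series of nonnegative terms.
\end{lemma}
\begin{proof}
Let $(\mm',\ell')$ be an independent copy of $(\mm,\ell)$, and let $\mathcal G$ be the event that $\mm$ and $\mm'$ are both good. Let $N_{cc'}$ count the points with $\ell_x=c$ and $\ell'_x=c'$. Counting the configurations compatible with both colourings gives
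\begin{equation}\label{eq:Psi}
 \E_{P_n}Z^2=\E[\one_{\mathcal G}\Psi],\qquad
 \Psi=\frac{T_s(N)\prod_{c,c'}T_s(N_{cc'})}{\prod_cT_s(N_c)\prod_{c'}T_s(N'_{c'})}.
\end{equation}
Define three probability distributions on $\Sigma^2$ by
\[
 \tau_{cc'}=\frac{N_{cc'}}N,\qquad \nu_{cc'}=\frac1{nr^2}\sum_vm_v(c)m'_v(c'),\qquad \omega_{cc'}=\frac{N_cN'_{c'}}{N^2}.
\]
Let $\cI=\KL(\tau\Vert\omega)$, where $\KL$ denotes relative entropy, and let $\alpha=(s-1)/s$. For multiples $j$ of $s$, Stirling's formula gives
\[
 T_s(j)=t_j\,(j/e)^{\alpha j}((s-1)!)^{-j/s},
\]
where $t_j>0$ and $t_j\to\sqrt s$. Therefore
\begin{equation}\label{eq:stirling}
 \Psi=t\,\one_{\{s\mid N_{cc'}\text{ for all }c,c'\}}\,e^{\alpha N\cI},
\end{equation}
where $t=O(1)$ always, and $t\to s^{k^2/2}$ when all the $N_{cc'}$ tend to infinity.

\begin{claim}\label{cl:UI}
With $\gamma=1-\frac1{2s}>\alpha$, we have $\E[\one_{\mathcal G}e^{\gamma N\cI}]=O(1)$.
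\end{claim}
{\em Proof of Claim \ref{cl:UI}}\\
Put $\eta=1/(8s)$ and $\gamma'=(1+\eta)\gamma<1$. We take $r$ so large that $\kappa>\gamma'$.

First condition on $\mm,\mm'$. At each vertex the two lists of $r$ colours are then paired by an independent uniform permutation. Apply \eqref{eq:BC} at each vertex, and then the inequality of arithmetic and geometric means to the $N$ resulting factors. For every $f:\Sigma^2\to[0,\infty)$ we get
\begin{equation}\label{eq:mgf}
 \E\Big[\prod_xf(\ell_x,\ell'_x)^\kappa\,\Big|\,\mm,\mm'\Big]\le\nu(f)^{\kappa N}\le e^{\kappa N(\nu(f)-1)},
\end{equation}
where $\nu(f)=\sum_z\nu_zf_z$.

We can write $\KL(\tau\Vert\nu)=\sum_zg_z(\tau_z)$, where $z$ runs over the support of $\nu$ and
\[
 g_z(u)=u\log(u/\nu_z)-u+\nu_z.
\]
The function $g_z$ vanishes at $\nu_z$ and increases as $u$ moves away from $\nu_z$. For each $z$, specify the integer $j_z=\lfloor Ng_z(\tau_z)\rfloor$ and the side of $\nu_z$ on which $\tau_z$ lies. If this specification is attainable, let $u_z$ be the point on that side with $Ng_z(u_z)=j_z$, and put $f_z=u_z/\nu_z$. For any $\tau$ meeting the specification, $u_z$ lies between $\nu_z$ and $\tau_z$. So, with $0\log0=0$,
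\[
 \sum_z\tau_z\log f_z-\nu(f)+1\ge\sum_zg_z(u_z)=\frac1N\sum_zj_z.
\]
By \eqref{eq:mgf} and Markov's inequality, the specification has probability at most $e^{-\kappa\sum_zj_z}$. Summing over specifications gives a bound that is uniform in $\mm,\mm'$:
\begin{equation}\label{eq:KLmoment}
 \E\big[e^{\gamma'N\KL(\tau\Vert\nu)}\mid\mm,\mm'\big]\le\Big(2\sum_{j\ge0}e^{\gamma'(j+1)-\kappa j}\Big)^{|\Sigma|^2}=O(1).
\end{equation}

Next we compare $\nu$ with $\omega$. On $\mathcal G$, (D2) shows that $h=\nu/\omega$ lies in $[0,2K]$. The variational inequality $\tau(g)\le\KL(\tau\Vert\nu)+\log\nu(e^g)$, with $g=\eta^{-1}\log h$, gives
\[
 \cI=\KL(\tau\Vert\nu)+\tau(\log h)\le(1+\eta)\KL(\tau\Vert\nu)+\eta\log\omega(h^{1+1/\eta}).
\]
Since $\omega(h)=1$, Taylor's theorem gives $\omega(h^{1+1/\eta})\le1+C_1\omega((h-1)^2)$, where $C_1$ depends only on $s$ and $K$. Let $\bar a'$ be the average of the $a'_v$, and put
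\[
 X=n^{-1/2}\sum_va_v(a'_v-\bar a')^\T.
\]
Then $\nu_{cc'}-\omega_{cc'}=\sqrt{p_cp_{c'}}\,X_{cc'}/(r^2\sqrt n)$, while $\omega_{cc'}\ge p_cp_{c'}/(4r^2)$ on $\mathcal G$. Thus $N\omega((h-1)^2)\le4\|X\|_F^2/r$, and on $\mathcal G$,
\begin{equation}\label{eq:split}
 \gamma N\cI\le\gamma'N\KL(\tau\Vert\nu)+\frac{4C_1}r\|X\|_F^2.
\end{equation}

Finally fix a good $\mm'$ and average over $\mm$. For any matrix $\Theta$, (D3) gives
\[
 \E e^{\langle\Theta,X\rangle}\le\exp\Big\{\frac Kn\sum_v\|\Theta(a'_v-\bar a')\|^2\Big\}\le e^{3K^2\|\Theta\|_F^2}.
\]
Let the entries of $\Theta$ be independent centred normal variables of variance $8C_1/r$. Averaging over $\Theta$, we obtain, for $r>48C_1K^2$,
\[
 \E e^{4C_1\|X\|_F^2/r}\le(1-48C_1K^2/r)^{-|\Sigma|^2/2}=O(1).
\]
The claim follows from this, \eqref{eq:KLmoment} and \eqref{eq:split}.\\
{\em End of proof of Claim \ref{cl:UI}}

The vector
\[
 \bz_n=N^{-1/2}\sum_x\phi(\ell_x)\otimes\phi(\ell'_x)\in\R^{k^2}
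\]
has mean zero and covariance matrix $I+\cC_n$. By the central limit theorem for bounded variables with a dependency graph of bounded degree \cite{JaCLT}, it converges in distribution to a centred normal vector $\bz$ with covariance $I+\cC$.

By Chebyshev's inequality, $\sqrt n(\tau-\pi\times\pi)$ is bounded in probability. If $\tau^{(1)},\tau^{(2)}$ are the marginals of $\tau$, then
\[
 \cI=\KL(\tau\Vert\pi\times\pi)-\KL(\tau^{(1)}\Vert\pi)-\KL(\tau^{(2)}\Vert\pi).
\]
Expand each term to second order, using the orthonormal basis $(1,\phi)\otimes(1,\phi)$. The marginal terms cancel, and so
\begin{equation}\label{eq:quadratic}
 N\cI-\tfrac12\|\bz_n\|^2\to0\quad\text{in probability}.
\end{equation}

\begin{claim}\label{cl:lattice}
The residues $(N_{cc'}\bmod s)_{c,c'\ge1}$ are asymptotically uniform and independent of $\bz_n$.
\end{claim}
{\em Proof of Claim \ref{cl:lattice}}\\
Let $\psi=\prod_{c,c'\ge1}\xi_{cc'}^{N_{cc'}}$, where the $\xi_{cc'}$ are $s$th roots of unity, not all equal to $1$. It suffices to show that $\E[\psi e^{i\langle u,\bz_n\rangle}]\to0$ for each fixed vector $u$. Given $\mm,\mm'$, this expectation is a product of one factor for each vertex, each of modulus at most $1$.

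Fix $c,c'$ with $\xi_{cc'}\ne1$. By (D2), (D4) and Chebyshev's inequality, w.h.p.\ at least $n/(2K^2)$ vertices have $m_v(c)\ge1$ and $m'_v(c')\ge1$. Colour $0$ is always present. So at such a vertex there are two outcomes that differ only in that the colour pairs $(c,c'),(0,0)$ are replaced by $(c,0),(0,c')$. Each has probability at least $(r!)^{-2}$, and their contributions differ by a factor $\xi_{cc'}+o(1)$. The modulus of the factor at this vertex is therefore bounded away from $1$.\\
{\em End of proof of Claim \ref{cl:lattice}}

By (D1), all the $N_{cc'}$ are divisible by $s$ as soon as the $k^2$ entries with $c,c'\ge1$ are. Claim \ref{cl:UI} shows that $\one_{\mathcal G}\Psi$ is uniformly integrable. So \eqref{eq:Psi}, \eqref{eq:stirling}, \eqref{eq:quadratic} and Claim \ref{cl:lattice} give
\[
 \E_{P_n}Z^2\to s^{k^2/2}s^{-k^2}\,\E e^{\alpha\|\bz\|^2/2}<\infty.
\]
Finiteness implies that $I-\alpha(I+\cC)=s^{-1}(I-(s-1)\cC)$ is positive definite, and the limit equals $\det(I-(s-1)\cC)^{-1/2}$. Furthermore,
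\begin{equation}\label{eq:trace}
 \tr\cC_n^j=N^{-j}\sum_{x_1\ne y_1}\cdots\sum_{x_j\ne y_j}\big(\tr(\Gamma_{x_1y_1}\cdots\Gamma_{x_jy_j})\big)^2\ge0.
\end{equation}
Taking $j$ large and odd shows that the spectral radius of $\cC$ is itself an eigenvalue. Hence $\|(s-1)\cC\|<1$, and expanding the logarithm of the determinant gives the series $S$.
\end{proof}

When $m_v(c)\equiv1$ we have $k=r-1$ and $\cC=I/(r-1)$. The limit is then $(\frac{r-1}{r-s})^{(r-1)^2/2}$, in agreement with \cite{FP}.

\section{Short cycles and their weights}\label{sec:cycles}
The relevant cycles alternate between the configuration and the dependency graph. A \emph{$j$-cycle} is a sequence of distinct points $x_1,y_1,\ldots,x_j,y_j$ with $x_i$ near $y_i$ for each $i$, taken up to its $2j$ rotations and reflections. It is \emph{present} if the pairs $\{y_i,x_{i+1}\}$, where $x_{j+1}=x_1$, are contained in $j$ distinct hyperedges. A \emph{loop} is a 1-cycle whose points belong to the same vertex. The \emph{weight} of a cycle is
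\[
 \delta=\tr(\Gamma_{x_1y_1}\cdots\Gamma_{x_jy_j}).
\]
By \eqref{eq:trace},
\begin{equation}\label{eq:cyclesum}
 \Big(\frac{s-1}N\Big)^j\sum_{j\text{-cycles}}\delta^2\to\frac{(s-1)^j}{2j}\tr\cC^j.
\end{equation}

The weights are bounded, and every cycle that is not a loop satisfies
\begin{equation}\label{eq:positive}
 1+\delta\ge r^{-2}.
\end{equation}
For $j=1$, \eqref{eq:phi} and (D1) give $1+\delta\ge\Pp(\ell_x=\ell_y=0)\ge r^{-2}$. For $j\ge2$, note that $\Gamma_{xy}$ has the same Frobenius norm as the matrix with entries $(\Pp(\ell_x=c,\ell_y=c')-\pi_c\pi_{c'})/\sqrt{\pi_c\pi_{c'}}$. If $x,y$ belong to $u,v$, this matrix is
\[
 \frac1r\E a_ua_v^\T\quad(u\ne v),\qquad\frac1{r-1}\big(\E a_va_v^\T-I+\sqrt\pi\sqrt\pi^\T\big)\quad(u=v).
\]
Hence $\|\Gamma_{xy}\|_F\le\sqrt{Kr}\,(2K+1)/(r-1)\le1/2$, and $|\delta|\le1/4$.

Fix $j_0$ and $\zeta>0$. Divide the cycles of length at most $j_0$ into finitely many classes $t$, according to their length, the value of $\lfloor\delta/\zeta\rfloor$, and whether they are loops. Pass to a subsequence along which, for every class, $|t|((s-1)/N)^j$ tends to a limit $\lambda_t$ and the average weight tends to a limit $\delta_t$. Here $j$ is the length of the cycles in $t$. We ignore classes with $\lambda_t=0$. Let $X_t$ count the cycles of class $t$ that are present.

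\begin{lemma}\label{lem:poisson}
The $X_t$ converge jointly to independent Poisson variables. The means are $\lambda_t$ under $P_n$ and $\lambda_t(1+\delta_t)$ under $Q_n$.
\end{lemma}
\begin{proof}
We compute mixed factorial moments. By (D3), $N_c=(1+O(n^{-1/4}))N\pi_c$ for all $c$, except with probability $e^{-\Omega(\sqrt n)}$. The exceptional event contributes $o(1)$ to each moment.

Consider a bounded collection of distinct present cycles, with point set $W$. Suppose that the nearness graph on $W$ has $a$ components and that $W$ meets $b$ hyperedges. Under either law the expected number of such collections is $O(n^{a+b-|W|})$. Each of these components and hyperedges contains at least two points of $W$. So the contribution is $O(1/n)$ unless they all contain exactly two. In that case the cycles are disjoint, and the pairs $(\ell_{x_i},\ell_{y_i})$ are mutually independent.

Such a collection is present under $P_n$ with probability asymptotic to $((s-1)/N)^j$, where $j$ is its total length. Under $Q_n$, up to a lower order error, each cycle contributes the further factor
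\[
 \E\prod_i\frac{\one_{\{\ell_{y_i}=\ell_{x_{i+1}}\}}}{\pi_{\ell_{y_i}}}=\E\prod_i\big(1+\langle\phi(\ell_{y_i}),\phi(\ell_{x_{i+1}})\rangle\big)=1+\delta.
\]
To see the last equality, expand the product. A term that uses some but not all of the inner products involves exactly one point of some pair $\{x_i,y_i\}$, and so has mean zero. Summing over collections gives the factorial moments of the stated limits.
\end{proof}

\section{Small-subgraph conditioning and contiguity}\label{sec:ssc}
Let $\mathcal A_n$ be events consisting of simple configurations. If $P_n(\mathcal A_n)\to0$, then $Q_n(\mathcal A_n)\to0$ by \eqref{eq:change}, Lemma \ref{lem:second} and Cauchy--Schwarz. For the converse, suppose that along a subsequence $Q_n(\mathcal A_n)\to0$ but $P_n(\mathcal A_n)\ge\beta>0$.

Let $S'=\sum_t\lambda_t\delta_t^2$. By \eqref{eq:cyclesum} and convexity, $S'\le S$. We can make $S-S'$ as small as we like by taking $j_0$ large and then $\zeta$ small. Put $Y=\E_{P_n}[Z\mid(X_t)]$. By \eqref{eq:change} and Lemma \ref{lem:poisson}, the value of $Y$ on the event $(X_t)=(x_t)$ tends to
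\[
 W(x)=\prod_t(1+\delta_t)^{x_t}e^{-\lambda_t\delta_t}.
\]
If the $\xi_t$ are independent Poisson variables with means $\lambda_t$, then $\E W(\xi)^2=e^{S'}$. So Fatou's lemma and Lemma \ref{lem:second} give
\begin{equation}\label{eq:variance}
 \limsup\E_{P_n}(Z-Y)^2=\limsup(\E_{P_n}Z^2-\E_{P_n}Y^2)\le e^S-e^{S'}.
\end{equation}
When $\xi_t=0$ for all classes of loops, $\log W(\xi)$ equals
\[
 V=-\sum_{t\text{ loops}}\lambda_t\delta_t+\sum_{t\text{ not loops}}\big(\xi_t\log(1+\delta_t)-\lambda_t\delta_t\big).
\]
The first sum is $O(1)$. By \eqref{eq:positive}, the second has mean and variance $O(S)$. Thus $\E V^2\le C_2$, where $C_2$ does not depend on $j_0$ or $\zeta$.

Let $0<y<1/3$. On $\mathcal A_n$ there are no loops, and either $Y<2y$, or $|Z-Y|>y$, or $Z\ge y$. The last case has probability at most $y^{-1}\E_{P_n}[Z\one_{\mathcal A_n}]=o(1)$. Using \eqref{eq:variance}, we conclude that
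\[
 \beta\le\frac{C_2}{\log^2(3y)}+\frac{e^S-e^{S'}}{y^2}.
\]
Choosing first $y$, then $j_0$ and then $\zeta$ gives a contradiction.

Under $P_n$ the configuration is simple with probability bounded away from zero, and conditional on this it projects to $H_{n,r,s}$; see \cite{FP}. By what we have just proved, the probability of being simple is also bounded away from zero under $Q_n$, and the two conditional laws are mutually contiguous. Together with Theorem \ref{thm:FP}, this proves Theorem \ref{thm:contig}.\qed

\section{Absorbing an arbitrary regular hypergraph}\label{sec:absorb}
We apply Theorem \ref{thm:contig} in the following form.

\begin{lemma}\label{lem:complete}
Let $M_1,\ldots,M_k$ be random edge-disjoint matchings in a given hypergraph $F$. Put
\[
 m_v(c)=\one_{\{M_c\text{ misses }v\}}\quad(1\le c\le k),\qquad m_v(0)=r-\sum_{c\ge1}m_v(c).
\]
If this is a $(K,\Delta)$-demand, with $r\ge r_1(s,K)$ and $\Delta$ fixed, then w.h.p.\ $F+U_{n,r,s}$ contains $k$ edge-disjoint perfect matchings.
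\end{lemma}
\begin{proof}
Consider the property that, for some possible outcome of $(M_1,\ldots,M_k)$, the edges can be coloured so that each $v$ lies in exactly $m_v(c)$ edges of colour $c$. It always holds for $H(\mm)$, so it holds w.h.p.\ for $U_{n,r,s}$. The edges of colour $c$ then complete $M_c$ to a perfect matching.
\end{proof}

Call a family of random vectors $(m_v)$ \emph{$B$-local} if it is determined by independent random choices, each $m_v$ depends on at most $B$ choices, each choice affects at most $B$ vectors, and any two values of $m_v$ are within Euclidean distance $B$. Such a family has a dependency graph of maximum degree at most $B^2$. Also,
\begin{equation}\label{eq:local}
 \E\exp\Big\{\sum_v\langle\theta_v,m_v-\E m_v\rangle\Big\}\le\exp\Big\{B^4\sum_v\|\theta_v\|^2\Big\}.
\end{equation}
Indeed, changing one choice changes the exponent on the left by at most $B\sum\|\theta_v\|$, summed over the affected vertices. The squares of these bounds add up to at most $B^4\sum_v\|\theta_v\|^2$, and \eqref{eq:local} is the bounded differences inequality.

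To make the means in (D2) exactly equal, we expose some of the random matchings and solve linear equations on them. For a $d$-regular hypergraph $G$, let $A_{uv}$ be the number of edges containing $u$ and $v$, with $A_{vv}=0$. Call $G$ a \emph{$\lambda$-expander} if
\[
 \Big\|\frac Ad-\frac{s-1}nJ\Big\|\le\lambda,
\]
where $J$ is the all-ones matrix. For fixed $\lambda$ and large $n$, its codegrees are then at most $2\lambda d$. The next lemma is proved in Appendix \ref{app:expander}. A right inverse of the kind in part (b) is one of the hypotheses in \cite{HZ}.

\begin{lemma}\label{lem:expander}
\begin{enumerate}[(a)]
\item For every $\lambda>0$ there is $d_0(\lambda)$ such that if $d=d(n)\ge d_0(\lambda)$, then w.h.p.\ $U_{n,d,s}$ is a $\lambda$-expander.
\item There is $\lambda_0=\lambda_0(s)>0$ with the following property. Let $G$ be a $d$-regular $\lambda_0$-expander. Let $G'\subseteq G$ and $V\subseteq[n]$, with each $v\in V$ in at most $d/(8s)$ edges outside $G'$. Then for every $\beta\in\R^V$ there is $y\in\R^{G'}$ with $\sum_{e\ni v}y_e=\beta_v$ for all $v\in V$ and $\|y\|_\infty\le8s\|\beta\|_\infty/d$.
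\end{enumerate}
\end{lemma}

We can now gain one perfect matching at a bounded cost.

\begin{lemma}\label{lem:step}
There is $r_2=r_2(s)$ such that if $H$ is $D$-regular with $D\ge1$, then w.h.p.\ $H+U_{n,r_2,s}$ contains $r_2+1$ edge-disjoint perfect matchings.
\end{lemma}
\begin{proof}
Fix $d\ge\max\{d_0(\lambda_0),16s^2\}$, put $t=d+s+2$, and let $r_2=d+r$ for a large constant $r$. Expose $d$ of the matchings. W.h.p.\ their union $G$ is a $\lambda_0$-expander. We define a hypergraph $F$ of maximum degree at most $2t$, a random subhypergraph $F'$ and a number $k$.

If $D\le t$, let $F'=F=H$ and $k=r+D-1$.

If $D>t$, we use the Beck--Fiala theorem \cite{BF}: edge weights in $[0,1]$ can be rounded to $\{0,1\}$ so that no weighted degree changes by more than $s$. Rounding the weights $t/D$ gives $F_0\subseteq H$ with all degrees in $[t-s,t+s]$. Lemma \ref{lem:expander}(b) gives $y\in[-\frac12,\frac12]^G$ with $\sum_{e\ni v}y_e=t-\deg_{F_0}(v)$ for all $v$. Let $F=F_0+G$ and $k=r+d+1$. Form $F'$ by adding each $e\in G$ to $F_0$ independently with probability $\frac12+y_e$. Then $\deg_{F'}(v)\ge d+2$ always, and $\E\deg_{F'}(v)=t+d/2$ for every $v$.

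In both cases we colour $F'$ properly with $k$ colours, as follows. Fix a partition of $F$ into $2st$ matchings and process these in turn. Each edge of $F'$ has its own uniform ordering of $[k]$, and takes the first colour not yet used on an edge that meets it. Let $M_c$ be the edges of colour $c$, and define $\mm$ as in Lemma \ref{lem:complete}.

We have $m_v(0)=r-k+\deg_{F'}(v)\in[1,2t]$, so (D1) holds, and the mean of $m_v(0)$ does not depend on $v$. By symmetry of the colours, $p_c=1-\E\deg_{F'}(v)/k\ge1/2$ for $c\ge1$. The colour of an edge depends only on choices within distance $2st$ in $F$, and $m_v(c)=1$ for all but $2t$ colours $c\ge1$. So $\mm$ is $B$-local, with $B$ depending on $s$ but not on $r$. By \eqref{eq:local}, $\mm$ is a $(K,B^2)$-demand with $K=K(s)$. Take $r\ge r_1(s,K)$ and apply Lemma \ref{lem:complete}.

If $D>t$, we obtain $k=r_2+1$ perfect matchings. If $D\le t$, we obtain $r+D-1$ perfect matchings in $H+U_{n,r,s}$. The remaining edges form one more, and $G$ supplies another $d$.
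\end{proof}

\paragraph{Proof of Theorem \ref{thm:absorb}.}
Let $C_0=2r_2$. Extra perfect matchings do no harm, so we consider $2D$ groups of $r_2$ random matchings, one group at a time. We maintain a regular remainder, initially $H$. If the remainder is nonempty and the conclusion of Lemma \ref{lem:step} holds for it and the new group, we remove the $r_2+1$ perfect matchings from their union. This lowers the degree of the remainder by one. Otherwise we set the group aside, since it is already factorized. The expected number of failures of Lemma \ref{lem:step} is $o(D)$. So w.h.p.\ there are at most $D$ failures, and the final remainder is empty.\qed

\section{From approximate to exact factorizations}\label{sec:main}
We will turn most of the colour classes of an optimal colouring of $H$ into perfect matchings, and absorb the rest by Theorem \ref{thm:absorb}. For a matching $M_c$ we write $L_c$ for the set of vertices that it misses. We first make these sets very small, then scatter them, and finally hide them in a random demand.

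The first step is an application of the nibble, proved in Appendix \ref{app:nibble}.

\begin{lemma}\label{lem:nibble}
For every $\eta>0$ there is $h_0$ such that the following holds for integers $h_0\le h\le k$. Let $M_1,\ldots,M_k$ be matchings with $|L_c|\le n/(2s)$, and suppose that each vertex is missed by at most $h$ of them. Then w.h.p.\ $M_1+\cdots+M_k+U_{n,4sh,s}$ contains $k$ edge-disjoint matchings such that each vertex is missed by at most $5sh$ of them, and on average they miss at most $\eta n$ vertices.
\end{lemma}

Now fix a small $\eps>0$ with $1/\eps$ an integer, and put
\[
 \rho=\frac\eps{100s},\quad\sigma=10s\rho,\quad p=\sigma-\rho,\quad t=\Big\lceil\frac{16s}\rho\Big\rceil,\quad\lambda=\min\Big\{\lambda_0,\frac1{5s^3t}\Big\}.
\]
Let $b$ be a sufficiently large multiple of $1/\eps$ and let $d=\eps b$. Then let $\delta>0$ be sufficiently small and $g$ sufficiently large, in terms of all of these.

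A \emph{block} is an edge-disjoint collection $(G,M_1,\ldots,M_b)$, where $G$ is a $d$-regular $\lambda$-expander and the $M_c$ are matchings. It is \emph{scattered} if $\sum_c|L_c\cap W|\le s^2$ for every ball $W$ of radius 2 in $G$.

\begin{lemma}\label{lem:scatter}
Let $(G,M_1,\ldots,M_b)$ be a block with $|L_c|\le\delta n$ for all $c$. Let $R$ be a $d'$-regular $\delta$-expander, and let $R'\subseteq R$ have minimum degree at least $d'/2$ and be edge-disjoint from the block. Then the block can be made scattered by adding edges of $R'$ to the $M_c$ and deleting other edges from them. Each vertex $v$ lies in at most $1+|\{c:v\in L_c\}|$ added edges.
\end{lemma}
\begin{proof}
Let $A$ be the matrix of $R$. For all vertex sets $X,Y$,
\begin{equation}\label{eq:mixing}
 \one_X^\T A\one_Y\le d'\big(s|X||Y|/n+\delta\sqrt{|X||Y|}\big).
\end{equation}
So every nonempty $X\subseteq L_c$ has a vertex lying in at most $2s\delta d'\le d'/4$ edges of $R$ that contain another vertex of $X$. We can therefore order $L_c$ so that each $v\in L_c$ lies in at least $d'/4$ edges of $R'$ containing no earlier vertex of $L_c$. Call these edges the \emph{options} for $(v,c)$.

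The \emph{footprint} of an option $e$ is the set of vertices within $G$-distance 2 of $e\setminus\{v\}$ or of an edge of $M_c$ meeting $e$. Its size is at most $q=s^4d^2$. We want to choose one option for each pair $(v,c)$ with $v\in L_c$ so that the footprints are disjoint. By Haxell's theorem \cite{Ha}, this is possible unless, for some nonempty set $I$ of pairs, a set $T$ of at most $2q|I|$ vertices meets all their footprints.

Suppose that such $I,T$ exist, and let $X$ be the set of vertices occurring in $I$. Then $|I|\le b|X|$ and $|X|\le b\delta n$. Let $Y$ consist of the vertices within $G$-distance 2 of $T$, together with all vertices that share an edge of some $M_c$ with one of them. Then $|Y|\le q'|X|$, where $q'$ depends only on $s$ and $b$. Every option for $(v,c)\in I$ contains a vertex of $Y$ other than $v$. So \eqref{eq:mixing} gives $1/4\le sq'b\delta+\delta\sqrt{q'}$, which is false for small $\delta$.

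For each $c$, go through $L_c$ in order. If $v$ is not yet covered, add its chosen option to $M_c$ and delete the edges of $M_c$ that meet it. The ordering and the disjointness of the footprints ensure that the edges added to $M_c$ are disjoint. No edge is added in two colours, since $s\ge3$. Every vertex now missed by $M_c$ lies in a deleted edge. If a ball of radius 2 contains such a vertex, then its centre lies in the corresponding footprint. The footprints are disjoint and each accounts for at most $s^2$ missed vertices, so the block is scattered. Finally, each vertex lies in at most one of the sets $e\setminus\{v\}$, which gives the last assertion.
\end{proof}

In the next lemma the leftover is hidden among random vacancies. The equalizing coin flips in its last step are a standard device from the nibble method.

\begin{lemma}\label{lem:random}
Every scattered block contains random edge-disjoint matchings $M'_1,\ldots,M'_b$ such that:
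\begin{enumerate}[(i)]
\item each $M'_c$ misses each vertex with probability exactly $p$;
\item always, each vertex is missed by at most $2\eps b$ of the $M'_c$;
\item the vectors $(\one_{\{M'_c\text{ misses }v\}})_{c\le b}$ are $B$-local, where $B$ depends only on $s$ and $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each pair $(v,c)$ with $v\in L_c$, choose $t$ edges of $G$ at $v$. We call this a \emph{star} of colour $c$, and call the vertices of its edges other than $v$ \emph{leaves}. We require that all the leaves of all the stars are distinct and lie outside $\bigcup_cL_c$. This can be done greedily. Since the block is scattered, at most $s^3t$ neighbours of $v$ are ever forbidden, and these exclude at most $2s^3t\lambda d<d$ edges at $v$.

Let $G_c$ consist of the edges of $G$ that avoid $L_c$ and belong to no star of any colour. A vertex outside $L_c$ lies in at most $2s^2\lambda d+s^2t+1\le3s^2\lambda d\le d/t$ edges outside $G_c$. Give weight $(1-p)/t$ to each star edge of colour $c$, and weight $\rho/d$ to each edge of $G_c$. Then the total weight at each vertex outside $L_c$ is within $2/t$ of $\rho$. By Lemma \ref{lem:expander}(b), we can correct these errors by changing each weight on $G_c$ by at most $16s/(td)\le\rho/d$. The resulting weights $y_c$ satisfy
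\begin{equation}\label{eq:weights}
 0\le y_c(e)\le\frac{2\rho}d\quad(e\in G_c),\qquad
 \sum_{e\ni v}y_c(e)=\begin{cases}1-p&v\in L_c,\\ \rho&v\notin L_c.\end{cases}
\end{equation}
We construct the matchings in three steps. All random choices are independent.

\emph{Step 1.} For each colour $c$, every star of colour $c$ \emph{proposes} one of its edges uniformly at random, and every edge of $G_c$ is proposed with probability $4\rho/d$. Every edge of $M_c$ is \emph{marked} with probability $2\sigma$.

A vertex is \emph{disturbed} in colour $c$ if it lies in an edge of $M_c$ that is marked or meets an edge proposed in colour $c$. This has probability at most $2\sigma+s(4\rho+1/t)\le\eps/4$. A vertex is \emph{overloaded} if it is disturbed in more than $\eps b$ colours. By Hoeffding's inequality this has probability at most $e^{-\eps^2b/2}\le\rho/s^2$, even conditional on all the choices in any one colour.

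\emph{Step 2.} Cancel the mark on any edge that contains an overloaded vertex. Cancel the proposal of $e$ in colour $c$ if $e$ meets another edge proposed in colour $c$, or is also proposed in another colour, or meets an edge of $M_c$ that contains an overloaded vertex.

Given that a star edge is proposed, it is cancelled with probability at most $4s\rho+\rho\le p$. For an edge of $G_c$ the corresponding probability is at most $4s\rho+s/t+4\rho b/d+\rho\le1/2$. In both cases $e$ has a surviving proposal in colour $c$ with probability at least $y_c(e)$. Similarly, an edge of $M_c$ has a surviving mark with probability at least $\sigma$.

\emph{Step 3.} Accept each surviving proposal according to a coin, biased so that the overall probability of accepting $e$ in colour $c$ is exactly $y_c(e)$. Delete the edges of $M_c$ that meet an edge accepted in colour $c$. By \eqref{eq:weights}, a given edge is deleted in this way with probability at most $s\rho\le\sigma$. Also delete each edge with a surviving mark according to a coin, biased so that its overall probability of deletion is exactly $\sigma$. Let $M'_c$ consist of the edges accepted in colour $c$ and the remaining edges of $M_c$.

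The $M'_c$ are edge-disjoint matchings. By \eqref{eq:weights}, a vertex of $L_c$ is covered by $M'_c$ with probability $1-p$, and any other vertex with probability $1-\sigma+\rho=1-p$. This proves (i). If the edge of $M_c$ at $v$ is deleted, then $v$ is disturbed in colour $c$ and is not overloaded. So $v$ is missed at most $\eps b+s^2\le2\eps b$ times, which proves (ii). Whether $v$ is covered depends only on choices within a bounded distance of $v$ in $G+M_1+\cdots+M_b$. This hypergraph has maximum degree at most $2b$, which proves (iii).
\end{proof}

A \emph{batch} consists of $g$ edge-disjoint blocks. Using many independent blocks increases the degree of the demand without increasing $K$.

\begin{lemma}\label{lem:batch}
Let $F$ be the union of a batch of scattered blocks, and let $r=3\eps bg$. Then w.h.p.\ $F+U_{n,r,s}$ contains $bg$ edge-disjoint perfect matchings.
\end{lemma}
\begin{proof}
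Apply Lemma \ref{lem:random} independently to the blocks. This gives $k=bg$ matchings; define $\mm$ from them as in Lemma \ref{lem:complete}. Then $p_c=p$ for $c\ge1$, and $\eps k\le m_v(0)\le3\eps k$. So (D1) holds, (D2) holds for $K\ge1/p$, and (D4) holds with $\Delta=gB^2$. The exponent on the left of (D3) equals
\[
 \sum_v\sum_{c\ge1}(\theta_v(c)-\theta_v(0))(m_v(c)-p).
\]
Applying \eqref{eq:local} to each block separately bounds the left side of (D3) by
\[
 \exp\Big\{2B^4\sum_v\Big(k\theta_v(0)^2+\sum_{c\ge1}\theta_v(c)^2\Big)\Big\}.
\]
Since $k\le p_0/\eps\le p_0/p$, (D3) holds with $K=2B^4/p$. This does not depend on $g$, so $r\ge r_1(s,K)$ for large $g$ and Lemma \ref{lem:complete} applies.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:main}.}
Let $h=\chi'(H)-D+\lceil\eps D\rceil$. We show that $Ch$ random matchings suffice whenever $D\ge D_0(s,\eps)$, with $C$ depending only on $s$. The theorem then follows by rescaling $\eps$ and using Theorem \ref{thm:absorb} for $D<D_0$. Theorem \ref{thm:absorb} also covers $h>D/(4s)$, so assume that $h\le D/(4s)$. Each stage below uses fresh random matchings.

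Partition $H$ into $\chi'(H)\le2D$ matchings. Each vertex is missed at most $h$ times, so at most $2sh$ of the matchings have $|L_c|>n/(2s)$. Set these aside. At least $D/2\ge h$ matchings remain, and we apply Lemma \ref{lem:nibble} to them with $\eta=\eps\delta$. Of the new matchings, at most $2\eps D\le2h$ miss more than $\delta n$ vertices. Set these aside too, together with fewer than $bg\le h$ others. We are left with $k$ matchings, where $bg\mid k$ and
\[
 D-(2s+3)h\le k\le2D.
\]

Split these matchings into groups of $b$, and collect the groups into sets of $g$. Give each group its own copy $G$ of $U_{n,d,s}$. A set of $g$ groups \emph{fails} if one of its copies is not a $\lambda$-expander; otherwise it is a batch of blocks.

Expose $R=U_{n,12sh,s}$, which is w.h.p.\ a $\delta$-expander. Apply Lemma \ref{lem:scatter} to the blocks one after another, taking $R'$ to be the unused part of $R$. This is possible because a vertex lies in at most $5sh+k/b\le6sh$ used edges in total.

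Now give each batch $3\eps bg$ further random matchings, and say that it also fails if the conclusion of Lemma \ref{lem:batch} does not hold. By Lemmas \ref{lem:expander}(a) and \ref{lem:batch}, each set of $g$ groups fails with probability $o(1)$. By Markov's inequality, w.h.p.\ the proportion that fail is at most $\eps$. We have then found at least $k-\eps k\ge D-(2s+5)h$ edge-disjoint perfect matchings.

The number of random matchings used so far is $4sh+12sh+4\eps k\le(16s+8)h$. Remove the perfect matchings that we have found from the union of these with $H$. What remains is regular of degree at most $(18s+13)h$. By Theorem \ref{thm:absorb}, w.h.p.\ it is absorbed by a further $C_0(18s+13)h$ random matchings.\qed

We do not know whether the term $\eps D$ in \eqref{eq:condition} can be removed.

\appendix
\section{Proof of Lemma \ref{lem:expander}}\label{app:expander}
(a) Dumitriu and Zhu \cite{DZ} proved that for fixed $d\ge s$, w.h.p.\ every nontrivial eigenvalue $\mu$ of the matrix $A$ of $H_{n,d,s}$ satisfies
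\[
 |\mu-s+2|\le2\sqrt{(s-1)(d-1)}+o(1).
\]
By Theorem \ref{thm:FP} there is $d_0$ such that $U_{n,d,s}$ is w.h.p.\ a $\lambda/2$-expander for each $d_0\le d<2d_0$. For general $d$, split the matchings into groups with sizes in this range. By Markov's inequality, w.h.p.\ only an $o(1)$ proportion of the groups are not $\lambda/2$-expanders. Every regular hypergraph is an $(s-1)$-expander, so the triangle inequality completes the proof.

(b) For $f\in\R^n$ put $f(e)=\sum_{v\in e}f_v$ and $\Phi(f)=d^{-1}\sum_{e\in G}|f(e)|$. Let $j_0=32s^2$ and $\lambda_0=2^{-j_0-2}$.

\begin{claim}\label{cl:l1}
$\Phi(f)\ge\|f\|_1/(4s)$.
\end{claim}
{\em Proof of Claim \ref{cl:l1}}\\
Normalize so that $\|f\|_1=n$. Since $\sum_{j\ge1}2^j|\{v:|f_v|>2^j\}|\le2n$, there is $t\in\{2,4,\ldots,2^{j_0}\}$ for which $X=\{v:|f_v|>t\}$ satisfies $t|X|\le2n/j_0$. Write $f=f'+f''$, where $f''=f\one_X$. At most $d|X|$ edges meet $X$, and $|f'(e)|\le st$ for all $e$. Hence
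\[
 \Phi(f)\ge\Phi(f')+\Phi(f'')-2st|X|\ge\Phi(f')+\Phi(f'')-\frac n{8s}.
\]
Put $w_v=\sqrt{|f''_v|}$. Separating the largest term of $f''(e)$ gives
\[
 |f''(e)|\ge\sum_{v\in e}w_v^2-\sum_{u,v\in e,\,u\ne v}w_uw_v,
\]
where the last sum is over ordered pairs. Therefore
\[
 \Phi(f'')\ge\|w\|_2^2-\frac{w^\T Aw}d\ge\Big(1-\lambda_0-\frac{s|X|}n\Big)\|f''\|_1\ge\frac12\|f''\|_1.
\]
The vector $f'+Af'/d$ has entries $d^{-1}\sum_{e\ni v}f'(e)$, so its $\ell_1$ norm is at most $s\Phi(f')$. Also $|\sum_vf'_v|\le\Phi(f')$, and so $\|Af'/d\|_1\le(s-1)\Phi(f')+\lambda_0tn$. Thus $\|f'\|_1\le2s\Phi(f')+n/4$. Altogether,
\[
 \Phi(f)\ge\frac n{2s}-\frac n{8s}-\frac n{8s}=\frac n{4s}.
\]
{\em End of proof of Claim \ref{cl:l1}}

If $f$ is supported on $V$, then the edges outside $G'$ contribute at most $\|f\|_1/(8s)$ to $\Phi(f)$. Suppose that no suitable $y$ exists. The separating hyperplane theorem then gives $f$, supported on $V$, with
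\[
 \langle f,\beta\rangle>\frac{8s\|\beta\|_\infty}d\sum_{e\in G'}|f(e)|\ge\|\beta\|_\infty\|f\|_1,
\]
which is impossible.\qed

\section{Proof of Lemma \ref{lem:nibble}}\label{app:nibble}
Given nonnegative edge weights, the \emph{load} of a vertex or a pair is the total weight of the edges containing it. We use Kahn's form \cite{Ka} of the Frankl--R\"odl--Pippenger theorem. For every $\zeta>0$ there is $\theta>0$ such that an $(s+1)$-uniform hypergraph with vertex loads at most $1$ and pair loads at most $\theta$ has a matching of size at least $1-\zeta$ times its total weight.

Let $\zeta=\eta/(6s)$, take the corresponding $\theta$, and put $d=4sh$ and $U=U_{n,d,s}$. Call $c$ \emph{active} if $|L_c|\ge\zeta n$. We leave the other matchings unchanged. Note that $s$ divides $|L_c|$. For each active $c$, independently, let $B_c$ be the union of $(s-1)|L_c|/s$ uniformly chosen edges of $M_c$. Put
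\[
 \beta_c=\frac{|B_c|}n=\frac{(s-1)|L_c|}n,\qquad w_c=\frac1{d\beta_c^{s-1}}\le w:=\frac1{d\zeta^{s-1}}.
\]
Thus $w\to0$ as $h_0\to\infty$.

Call $(e,c)$ a \emph{candidate} if $e\in U$ has one vertex in $L_c$, and its other vertices lie in distinct edges of $M_c$ inside $B_c$. Form an auxiliary hypergraph with an edge $\{e\}\cup(e\times\{c\})$ of weight $w_c$ for each candidate. In each of the $d$ random matchings, the edge at a given vertex of $L_c$ forms a candidate with $c$ with probability $(1+o(1))\beta_c^{s-1}$. For a vertex of $B_c$ the probability is $(1+o(1))(s-1)(|L_c|/n)\beta_c^{s-2}$, which is asymptotically the same. In particular, the expected total weight is $(1+o(1))\Lambda$, where $\Lambda=\sum_{c\text{ active}}|L_c|$.

Condition on $B_c$ and on one of the random matchings, and let $(e,c)$ be a candidate with $e$ in that matching. The other matchings and the other sets $B_{c'}$ are still independent, and we have the following estimates.
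\begin{enumerate}[(i)]
\item For $v\in e$, the load of $(v,c)$ has mean at most $1+w+o(1)$ and variance at most $2w$.
\item At most $sh$ colours $c'$ have $e\cap L_{c'}\ne\emptyset$. For each active $c'\ne c$ among them, $(e,c')$ is a candidate with probability at most $(|B_{c'}|/(n-|L_{c'}|))^{s-1}\le2\beta_{c'}^{s-1}$. So the load of $e$ has mean at most $w+2sh/d=w+1/2$ and variance at most $w$.
\item Each pair in the auxiliary edge of $(e,c)$ has expected load at most $w(1+sd/n)=w+o(1)$.
\item The number of sets $B_{c'}$ containing a given vertex has mean at most $1+2\sum_{c'}\beta_{c'}\le2sh$, and variance at most $2sh$.
\end{enumerate}
Call $(e,c)$ \emph{safe} if every vertex in an edge of $M_c$ meeting $e$ lies in at most $4sh$ of the sets $B_{c'}$. For large $h_0$ and $n$, the inequalities of Chebyshev and Markov show that with probability at least $1-\zeta$ our candidate is safe, its vertex loads are at most $1+\zeta$, and its pair loads are at most $\theta$.

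Delete the candidates for which this fails, divide the weights by $1+\zeta$, and apply Kahn's theorem. If $Y$ is the largest size of an auxiliary matching of safe candidates, we get $\E Y\ge(1-4\zeta)\Lambda$. Fix sets $B_c$ for which the conditional expectation satisfies the same bound. Swapping two vertices in one of the $d$ random matchings changes $Y$ by at most 2. Since $d\le4sk$, Azuma's inequality gives
\[
 \Pp\big(Y<(1-4\zeta)\Lambda-\zeta kn\big)\le\exp\{-\Omega(k^2n/d)\}=o(1).
\]
So w.h.p.\ $\Lambda-Y\le5\zeta kn$.

For each $(e,c)$ in an auxiliary matching of size $Y$, add $e$ to $M_c$ and delete the edges of $M_c$ that it meets. This gives edge-disjoint matchings. Since the candidates are safe, each vertex is missed at most $h+4sh\le5sh$ times. For active $c$, the new matching misses only vertices of $L_c\cup B_c$, a set of size $s|L_c|$ that contains all its added edges. Hence the total number of missed vertices, over all $k$ matchings, is at most $\zeta kn+s(\Lambda-Y)\le\eta kn$.\qed

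\end{document}
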